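\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calN}{\mathcal N}
\newcommand{\calQ}{\mathcal Q}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Dimension-free stability in the Banach isometric conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
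The Banach isometric conjecture, now a theorem, says that a real normed space is Euclidean if its $k$-dimensional subspaces are mutually isometric for some $k\geq2$ smaller than its dimension. We prove that this rigidity is stable uniformly in the dimension. If $\alpha n\leq k\leq(1-\alpha)n$, and any two $k$-dimensional subspaces of an $n$-dimensional normed space are within Banach--Mazur distance $1+\delta$, then the space is within $1+\epsilon$ of Euclidean space, where $\delta$ depends only on $\alpha$ and $\epsilon$. This is the almost isometric form of the homogeneous space theorem of Bourgain and of Mankiewicz and Tomczak-Jaegermann. The norm need not be symmetric.
\end{abstract}

\maketitle

\section{Introduction and results}

Banach \cite{Ba} asked in 1932 whether the following is true.

\begin{Theorem}\label{thm:banach}
Let $V$ be a real vector space with a symmetric norm, and let $2\leq k<\dim V$. If all $k$-dimensional subspaces of $V$ are linearly isometric, then the norm is Euclidean.
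\end{Theorem}

Auerbach, Mazur and Ulam \cite{AMU} treated $k=2$. Gromov \cite{Gr} proved the statement for even $k$, and for every $k$ when $\dim V\geq k+2$. Further cases were obtained in \cite{BHJM,IMN}, and the remaining ones were settled in a recent preprint of Lu and Yang \cite{LY}.

Two quantitative versions of the question have been studied. Both use the Banach--Mazur distance $d_{BM}(V,W)=\inf\|T\|\|T^{-1}\|$, the infimum being over linear bijections $T:V\to W$. The isomorphic version is Milman's finite-dimensional homogeneous space problem. It was solved by Bourgain \cite{Bo} for small proportions, and by Mankiewicz and Tomczak-Jaegermann for all proportions.

\begin{Theorem}[\cite{MT}]\label{thm:MT}
For $\kappa\in(0,1)$ and $\Lambda\geq1$ there is $D(\kappa,\Lambda)$ with the following property. If $V$ is an $n$-dimensional symmetric normed space whose $\lfloor\kappa n\rfloor$-dimensional subspaces are mutually $\Lambda$-isomorphic, then $d_{BM}(V,\ell_2^n)\leq D(\kappa,\Lambda)$.
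\end{Theorem}

The almost isometric version was formulated by Aishwarya and Faifman \cite{AF}, for norms that need not be symmetric. They conjectured that $V$ is $(1+\epsilon)$-Euclidean once its $k$-dimensional subspaces are mutually $(1+\delta)$-isomorphic, for some $\delta=\delta(n,k,\epsilon)>0$. They proved this for $k=2$, with $\epsilon=cn^2\delta^{1/3}$.

For fixed $n$ and $k$, their conjecture now follows from Theorem \ref{thm:banach} by compactness, but with no control of $\delta$ as the dimension grows. Theorem \ref{thm:MT} is uniform in the dimension, but its bound $C(\kappa)\Lambda^2$ does not approach $1$ as $\Lambda\to1$. Combining it with the Dvoretzky--Milman theorem gives $(1+\epsilon)$-Euclidean subspaces only of dimension $c(\epsilon)n$, where $c(\epsilon)\to0$ as $\epsilon\to0$. None of this decides, for instance, whether a space whose half-dimensional subspaces are almost isometric must be almost Euclidean.

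\subsection{Results}

We show that it must, and that the same holds for every proportion. From now on a \emph{norm} is a convex, positively homogeneous function that is positive away from the origin. It is not assumed to be even.

\begin{Theorem}\label{thm:main}
For all $\alpha,\epsilon\in(0,1)$ there is $\delta=\delta(\alpha,\epsilon)>0$ with the following property. Let $V$ be an $n$-dimensional real normed space and $2\leq k\leq(1-\alpha)n$. Assume that $d_{BM}(E,E')<1+\delta$ for all $k$-dimensional subspaces $E,E'\subset V$. Then $d_{BM}(E,\ell_2^k)<1+\epsilon$ for every such $E$.
\end{Theorem}

When $k$ is proportional to $n$, the conclusion passes to the whole space.

\begin{Theorem}\label{thm:whole}
For all $\alpha,\epsilon\in(0,1)$ there is $\delta=\delta(\alpha,\epsilon)>0$ with the following property. Let $V$ be an $n$-dimensional real normed space, $k\geq2$, and $\alpha n\leq k\leq(1-\alpha)n$. Assume that $d_{BM}(E,E')<1+\delta$ for all $k$-dimensional subspaces $E,E'\subset V$. Then $d_{BM}(V,\ell_2^n)<1+\epsilon$.
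\end{Theorem}

Thus, for $\lfloor\kappa n\rfloor\geq2$, the best constant in Theorem \ref{thm:MT} tends to $1$ as $\Lambda\to1$. Taking $\alpha=1/n$ recovers the conjecture of \cite{AF} on normed spaces. By polarity we also get a statement about projections.

\begin{Corollary}
Let $\alpha,\epsilon,\delta,n,k$ be as in Theorem \ref{thm:whole}, and let $K\subset\R^n$ be an origin-symmetric convex body. If the central $k$-dimensional sections of $K$ are mutually within Banach--Mazur distance less than $1+\delta$, then $K$ is within $1+\epsilon$ of an ellipsoid. The same holds for $k$-dimensional projections.
\end{Corollary}

Some lower bound on $k$ is needed in Theorem \ref{thm:whole}. If $\frac12-\frac1p=\frac1{\log n}$, then $d_{BM}(\ell_p^n,\ell_2^n)=e$, while by \cite{Le} every $k$-dimensional subspace of $\ell_p^n$ is $k^{1/\log n}$-Euclidean.

Our proof gives no explicit value of $\delta(\alpha,\epsilon)$. We do not treat uniformity as $k/n\to1$, nor the affine form of the conjecture in \cite{AF}. The preprint \cite{LY} is used only for the finitely many pairs with $n=k+1\leq1/\alpha$.

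\subsection{Ideas and plan of the proof}

We argue by contradiction, along a sequence of spaces with $\delta\to0$. In the main case $k\to\infty$, and there we use no topology. By Theorem \ref{thm:MT}, the norm $f$ is equivalent to a Euclidean norm. We study its Gaussian smoothing $F$. In each of three steps we compare a specially chosen subspace with a different one, to which it must be almost isometric.

In section \ref{sec:gradients} we show that the gradients of $F$ along a subspace of dimension $\theta n$ span, approximately, only $C\theta n$ dimensions. A first bound comes from comparing Gaussian measure with the size of a net of operators. This method goes back to Gluskin \cite{Gl} and also underlies \cite{Bo,MT}. We then improve the bound by passing to a subspace that annihilates as many gradients as possible.

In section \ref{sec:hessians} we deduce that the Hessians of $F$ span a finite-dimensional space, modulo matrices of small trace norm. Restriction to a random subspace preserves their ranks as far as possible, by a theorem of free probability, while restriction to a suitable subspace does not. This forces all Hessians to be proportional, so we may take them to be scalar.

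In section \ref{sec:extremal} we show that the gradient at $z$ is then close to $cz+h$, where $h$ takes at most $C^n$ values and $C$ \emph{does not depend on the accuracy}. The count is Shannon's sphere-packing argument \cite{Sh}. A related link between the complexity of gradients and the size of Hessians appears in the work of Eldan \cite{El}. A random subspace stays away from all values of $h$ that are not small. Yet every subspace contains an extremal pair of points for $F$, and the value of $h$ at such a pair lies near the subspace. Hence $h$ is small there, and it follows that $F$ is nearly constant on a large sphere. The extremal problem is modelled on the doubling of variables in \cite{CIL}.

Theorems \ref{thm:main} and \ref{thm:whole} are deduced in section \ref{sec:banach}.

\section{Preliminaries}

We write $|\cdot|$ for the Euclidean norm and $P_E$ for the orthogonal projection onto $E$. For a matrix $A$, $\|A\|$ is the operator norm and $\|A\|_{HS}$ the Hilbert--Schmidt norm. For $n\times n$ matrices we use the normalized norms $\|A\|_1=\frac1n\tr|A|$ and $\|A\|_2=n^{-1/2}\|A\|_{HS}$. A linear map between subspaces of $\R^n$ is extended by zero on the orthogonal complement of its domain.

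We use Gaussian concentration, the Gaussian Poincar\'e inequality and Urysohn's inequality freely; see \cite{AGM}. Recall that a standard Gaussian matrix with at most $n$ rows and columns has norm at most $3\sqrt n$ with probability at least $1-e^{-n/2}$.

Fix $\kappa\in(0,1)$, $\alpha=1-\kappa$, and a free ultrafilter $\omega$ on $\mathbb N$.

\begin{Definition}
A \emph{homogeneous sequence} consists of norms $f_\nu$ on $\R^{n_\nu}$, integers $k_\nu$ and numbers $\delta_\nu\to0$, with $n_\nu\to\infty$ and $k_\nu/n_\nu\to\kappa$, such that any two $k_\nu$-dimensional subspaces of $(\R^{n_\nu},f_\nu)$ are at distance less than $1+\delta_\nu$, and for some constant $D\geq1$,
\begin{equation}\label{eq:D}
|x|\leq\max(f_\nu(x),f_\nu(-x))\leq D|x|.
\end{equation}
\end{Definition}

Sections \ref{sec:gradients}--\ref{sec:extremal} prove the following form of Theorem \ref{thm:main}.

\begin{Theorem}\label{thm:seq}
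In a homogeneous sequence, $\lim_\omega d_{BM}(E_\nu,\ell_2^{k_\nu})=1$ for all $k_\nu$-dimensional subspaces $E_\nu$.
\end{Theorem}

Until section \ref{sec:banach} we fix a homogeneous sequence and suppress the index $\nu$. Thus vectors, matrices and subspaces are sequences, and \emph{bounded} means bounded uniformly in $\nu$. Limits and $o(1)$ refer to $\omega$, and estimates are required only on a set of indices in $\omega$. Constants, and the parameters $\epsilon,\eta,\theta,\lambda,\sigma,\tau,\zeta,s,t,R$, do not depend on $\nu$. A limit that holds for every bounded $z$ holds uniformly on each ball, as one sees by choosing a worst point for each $\nu$.

The function $f$ is $D$-Lipschitz. If $\dim Z\leq k=\dim E$, there is a linear map $T:Z\to E$ with $f\leq f\circ T\leq(1+\delta)f$. We call such a map an \emph{almost isometry}. It satisfies
\[
D^{-1}|x|\leq|Tx|\leq2D|x|,\qquad |f(Tx)-f(x)|\leq\delta D|x|\qquad(x\in Z).
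\]

Let $g$ be a centered Gaussian vector in $\R^n$ with covariance $I/n$. Put
\[
F_t(x)=\E f(x+\sqrt t\,g),\qquad F=F_1,\qquad H=\nabla^2F.
\]
These functions $F_t$ are smooth, convex and $D$-Lipschitz, and $|F_t-f|\leq D\sqrt t$. By homogeneity,
\begin{equation}\label{eq:scaling}
\nabla F_t(x)=\nabla F(x/\sqrt t),\qquad \nabla^2F_t(x)=t^{-1/2}H(x/\sqrt t).
\end{equation}

\begin{Lemma}\label{lem:hermite}
For all $z$ and $\tau\in(0,1)$ we have $\|H(z)\|_2\leq D$ and
\[
\E\big|\nabla F_{1-\tau}(z+\sqrt\tau g)-\nabla F(z)-\sqrt\tau H(z)g\big|^2\leq D^2\tau^2.
\]
\end{Lemma}

\begin{proof}
Let $\nabla f(z+g)=\sum_j\psi_j(g)$ be the Hermite expansion, so that $\sum_j\E|\psi_j|^2\leq D^2$. Here $\psi_0=\nabla F(z)$, and $\psi_1(g)=H(z)g$ by integration by parts. Mehler's formula gives $\nabla F_{1-\tau}(z+\sqrt\tau g)=\sum_j\tau^{j/2}\psi_j(g)$. Both claims follow.
\end{proof}

The next lemma allows us to transport $F$ by almost isometries.

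\begin{Lemma}\label{lem:sample}
Let $L=\lfloor\sqrt n\rfloor$. There are $w_1,\dots,w_L$ with $|w_j|\leq2$ such that $F(x)=\frac1L\sum_jf(x+w_j)+o(1)$ for all bounded $x$.
\end{Lemma}

\begin{proof}
Take independent copies of $g$. For fixed $x$, the average differs from $F(x)$ by more than $L^{-1/4}$ with probability at most $2\exp(-n\sqrt L/2D^2)$. The ball of radius $L$ has a $1/L$-net with at most $(3L^2)^n$ points. A union bound and the Lipschitz property finish the proof.
\end{proof}

We fix these vectors, and write $Z^+=Z+\spn(w_1,\dots,w_L)$. For a compact convex set $K$, let $w(K)$ be the average of its support function over the unit sphere.

\begin{Lemma}\label{lem:width}
Let $m\geq\kappa n/3$, $x\in\R^n$, $A,s>0$, and let $Y:\R^m\to\R^n$ be linear with $\|Y\|\leq3$. The set
\[
K(x,Y)=\{a\in\R^m:\ \ip ay\leq F(x+Yy)-F(x)+As\ \text{ whenever }|y|\leq\sqrt s\}
\]
satisfies $w(K(x,Y))\leq C\sqrt s$, where $C$ depends only on $A,D,\kappa$.
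\end{Lemma}

\begin{proof}
Let $u$ be uniform on $S^{m-1}$ and $\gamma$ standard Gaussian in $\R^m$. By Jensen's inequality in the radial variable,
\[
\E F(x+\sqrt s\,Yu)\leq\E F\big(x+\sqrt s\,Y\gamma/\E|\gamma|\big).
\]
As $(\E|\gamma|)^2\geq m/2$, the Gaussian vector on the right has covariance at most $\tau I/n$, where $\tau=18sn/m$. By convexity the right side is at most $F_{1+\tau}(x)\leq F(x)+D\tau/2$. Hence $\sqrt s\,w(K(x,Y))\leq As+D\tau/2$.
\end{proof}

Finally, we need the following facts about random compressions.

\begin{Theorem}[\cite{Vo,CS,NS,BB}]\label{thm:free}
Let $Q$ be a bounded sequence of real symmetric $n\times n$ matrices whose eigenvalue distributions converge to $\mu$. Let $E$ be a uniformly random $k$-dimensional subspace, with $k/n\to\kappa$. Then the eigenvalue distribution of the compression of $Q$ to $E$ converges in probability to the image of $\mu^{\boxplus1/\kappa}$ under $x\mapsto\kappa x$. The mass of this measure at $0$ is
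\[
\max\Big(0,\,1-\frac{1-\mu(\{0\})}{\kappa}\Big).
\]
\end{Theorem}

The convergence is asymptotic freeness \cite{Vo,CS} combined with the compression theorem of Nica and Speicher \cite{NS}. The formula for the atom is due to Belinschi and Bercovici \cite{BB}. The statement also holds along $\omega$, since a failure along $\omega$ would give a failure along a subsequence.

\section{Gradients along small subspaces}\label{sec:gradients}

A sequence $u_1,\dots,u_N$ is \emph{$\eta$-independent} if $\dist(u_i,\spn(u_1,\dots,u_{i-1}))>\eta$ for all $i$. For a subspace $Z$ put
\[
\calG_R(Z)=\{\nabla F(x):x\in Z,\ |x|\leq R\}.
\]
Let $N(\theta,\eta,R)$ be the greatest length of an $\eta$-independent sequence in $\calG_R(Z)$, over all $Z$ with $\dim Z\leq\theta n$. Define
\[
r(\theta)=\sup_{\eta,R>0}\ \lim N(\theta,\eta,R)/n.
\]
This is a nondecreasing function of $\theta$. If $\dim Z\leq\theta n$, a maximal independent sequence shows that $\calG_R(Z)$ lies within $\eta$ of a subspace of dimension at most $(r(\theta)+o(1))n$.

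\begin{Proposition}\label{prop:linear}
There is $C_0$ such that $r(\theta)\leq C_0\theta$ for all small $\theta>0$.
\end{Proposition}

We first show that $r(\theta)<1$ for small $\theta$.

\begin{Lemma}\label{lem:entropy}
For $0<\theta<\kappa/2$ we have $r(\theta)\leq\kappa+4\theta$.
\end{Lemma}

\begin{proof}
Let $u_i=\nabla F(x_i)$, $1\leq i\leq N$, be $\eta$-independent, with $x_i\in Z$, $|x_i|\leq R$ and $\dim Z\leq\theta n$. Fix a $k$-dimensional subspace $E$ and $s\in(0,1)$, and put $m=\lfloor k/2\rfloor$. Constants in this proof do not depend on $s$.

For each $Y:\R^m\to\R^n$ with $\|Y\|\leq3$, choose an almost isometry $T_Y:Z^++Y(\R^m)\to E$. The maps $T_Y|_{Z^+}$ and $T_YY$ are bounded and take values in $E$. We can therefore divide the maps $Y$ into at most
\[
(C/s)^{k\dim Z^+}(C/\sqrt s)^{km}
\]
classes so that, within a class, $T_Y|_{Z^+}$ varies by at most $s$ and $T_YY$ by at most $\sqrt s$ in operator norm. By Lemma \ref{lem:sample}, for $|y|\leq1$,
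\[
F(x_i+Yy)=\frac1L\sum_jf\big(T_Y(x_i+w_j)+T_YYy\big)+o(1).
\]
If $Y,Y_0$ are in the same class and $|y|\leq\sqrt s$, it follows that $F(x_i+Yy)\leq F(x_i+Y_0y)+As$, where $A=D(R+4)$. By convexity, $\ip{Y^*u_i}y\leq F(x_i+Yy)-F(x_i)$. Thus
\begin{equation}\label{eq:event}
Y^*u_i\in K(x_i,Y_0)\qquad\text{for all }i.
\end{equation}
By Lemma \ref{lem:width} and Urysohn's inequality, each of these sets has volume at most $(C\sqrt{s/m})^m$.

Now let $Y$ have independent Gaussian entries of variance $1/n$. Given $Y^*u_1,\dots,Y^*u_{i-1}$, the vector $Y^*u_i$ has density at most $(n/2\pi\eta^2)^{m/2}$. So for fixed $Y_0$, the event \eqref{eq:event} has probability at most $(C\sqrt s/\eta)^{mN}$. Choosing one $Y_0$ in each class, we get
\[
\tfrac12\leq\mathbb P(\|Y\|\leq3)\leq(C/s)^{k\dim Z^+}(C/\sqrt s)^{km}(C\sqrt s/\eta)^{mN}.
\]
Take logarithms, divide by $\frac12mn\log(1/s)$, pass to the limit along $\omega$, and then let $s\to0$. This gives $\lim N/n\leq\kappa+4\theta$.
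\end{proof}

Next we show that every $k$-dimensional subspace detects $r$. Some care is needed, because an almost isometry controls the values of a function but not its gradient.

\begin{Lemma}\label{lem:transfer}
Let $0<\theta<\kappa/3$, $b\geq0$, and let $E$ be a $k$-dimensional subspace. Assume that for all $\eta',R'>0$ and all $Z_1$ with $\dim Z_1\leq3\theta n$, the set $P_E\,\calG_{R'}(Z_1)$ lies within $\eta'$ of a subspace of dimension at most $(b+o(1))n$. Then $\min(r(\theta),\kappa-2\theta)\leq b$.
\end{Lemma}

\begin{proof}
Otherwise there is an $\eta$-independent sequence $u_i=\nabla F(x_i)$, $1\leq i\leq N$, with $x_i\in Z$, $|x_i|\leq R$, $\dim Z\leq\theta n$, $N\leq(\kappa-2\theta)n$ and $\lim N/n>b$. Choose a $k$-dimensional subspace $U$ containing $Z^+$ and all $u_i$. Fix $s\in(0,1)$; the constants $C,C_1$ do not depend on it. Let $K_i\subset U$ be the set of Lemma \ref{lem:width} for $x=x_i$, $A=1$, and $Y$ the inclusion of $U$. It contains $u_i$.

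\textit{Step 1: there is $U_0\subset U$ with $\dim U_0\leq\theta n$ such that for all $i$,}
\begin{equation}\label{eq:escape}
|v|\leq C(\sqrt s+|P_{U_0}v|)\qquad\text{whenever }v\in K_i-u_i.
\end{equation}
Let $l=\lfloor\theta n\rfloor$, and let $\Gamma:U\to\R^l$ be a standard Gaussian matrix. Put $\rho=C_1\sqrt s$ and $S_i=\{v\in K_i-u_i:|v|=\rho\}$. If $S_i$ is nonempty, Gordon's inequality \cite{Go} gives
\[
\E\min_{v\in S_i}|\Gamma v|\geq\frac{\rho\,l}{\sqrt{l+1}}-\sqrt k\,w(K_i).
\]
For large $C_1$ this is at least $\rho\sqrt l/2$. By concentration, the minimum is at least $\rho\sqrt l/4$ with probability at least $1-e^{-l/32}$. So we can choose $\Gamma$ for which this holds for all $i$, and $\|\Gamma\|\leq3\sqrt k$. Let $U_0=(\ker\Gamma)^\perp$. Then $|v|\leq C|P_{U_0}v|$ on each $S_i$. Since $K_i-u_i$ is convex and contains $0$, \eqref{eq:escape} follows.

\textit{Step 2: approximate $u_i$ by gradients taken inside $E$.}
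Let $T:U\to E$ be an almost isometry, let $t=(s/4D)^2$, and define a smooth convex function on $U$ by
\[
G(y)=\frac1L\sum_jF_t\big(T(y+w_j)\big).
\]
By Lemma \ref{lem:sample}, $|G(y)-F(y)|\leq s/2$ for $|y|\leq R+1$. Put $Z'=Z+U_0$. Let $y_i$ minimize $G(y)-\ip{u_i}y+|y-x_i|^2$ over $y\in Z'$ with $|y-x_i|\leq1$. As $x_i$ minimizes $F-\ip{u_i}\cdot$, we have $|y_i-x_i|^2\leq s$. So the minimum is interior, and $a_i=\nabla G(y_i)\in U$ satisfies
\[
P_{Z'}(a_i-u_i)=-2(y_i-x_i).
\]
In particular $\ip{a_i}{y_i-x_i}\leq\ip{u_i}{y_i-x_i}\leq F(y_i)-F(x_i)$. For $y\in U$ with $|y|\leq\sqrt s$ we get
\[
\ip{a_i}y\leq G(x_i+y)-G(y_i)+\ip{a_i}{y_i-x_i}\leq F(x_i+y)-F(x_i)+s.
\]
Thus $a_i\in K_i$, and \eqref{eq:escape} gives $|a_i-u_i|\leq C\sqrt s$.

\textit{Step 3: count dimensions.}
By \eqref{eq:scaling}, $a_i$ is the image under $T^*$ of an average of points of $P_E\,\calG_{R'}(Z_1)$, where $Z_1=T((Z')^+)$ and $R'=2D(R+3)/\sqrt t$. Apply the assumption with $\eta'=\sqrt s$. We find that all $u_i$ lie within $C\sqrt s$ of a subspace of dimension $d=\lceil(b+o(1))n\rceil<N$.

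Let $\lambda_1\geq\dots\geq\lambda_N$ be the singular values of the matrix with columns $u_i$. Then $\prod\lambda_j\geq\eta^N$, $\sum\lambda_j^2\leq D^2N$, and $\sum_{j>d}\lambda_j^2\leq C^2sN$. Applying the arithmetic--geometric mean inequality separately to $j\leq d$ and $j>d$ gives
\[
\eta^N\leq(2D)^N(C\sqrt s)^{N-d}.
\]
Since $\lim(N-d)/n$ is positive and independent of $s$, this fails for small $s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
Let $\theta_0<\min(\alpha/4,\kappa/2)$ be a point where the monotone function $r$ is differentiable, and let $\epsilon>0$. Choose $\eta,R$, a subspace $Z_0$ with $\dim Z_0\leq\theta_0n$, and an $\eta$-independent sequence in $\calG_R(Z_0)$ whose span $W$ has $\lim\dim W/n\geq r(\theta_0)-\epsilon$. Choose a $k$-dimensional subspace $E$ that contains $W^\perp$ or is contained in it. Then
\[
\dim P_EW=(\dim W-(n-k))_+\leq\big((r(\theta_0)-\alpha)_++o(1)\big)n.
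\]

Let $\dim Z_1\leq3\theta n$, $\eta'\leq\eta$ and $R'\geq R$. Append points of $\calG_{R'}(Z_1)$ to our sequence for as long as it remains $\eta'$-independent. The resulting sequence lies in $\calG_{R'}(Z_0+Z_1)$. So at most $(r(\theta_0+3\theta)-r(\theta_0)+\epsilon+o(1))n$ points are appended, and $\calG_{R'}(Z_1)$ lies within $\eta'$ of the span of the whole sequence. Apply Lemma \ref{lem:transfer} and let $\epsilon\to0$. We obtain
\[
\min(r(\theta),\kappa-2\theta)\leq(r(\theta_0)-\alpha)_++r(\theta_0+3\theta)-r(\theta_0).
\]
By Lemma \ref{lem:entropy}, $(r(\theta_0)-\alpha)_+<\kappa$. Hence for small $\theta$,
\begin{equation}\label{eq:drop}
r(\theta)\leq(r(\theta_0)-\alpha)_++C(\theta_0)\theta.
\end{equation}
Let $\theta\to0$ and then $\theta_0\to0$. This gives $r(0+)\leq(r(0+)-\alpha)_+$, so $r(0+)=0$. We may therefore choose $\theta_0$ with $r(\theta_0)<\alpha$, and then \eqref{eq:drop} is the claim.
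\end{proof}

\section{Hessians of the smoothed norm}\label{sec:hessians}

Let $\calB$ be the space of sequences of symmetric $n\times n$ matrices bounded in operator norm. Let $\calH$ be the space of such sequences bounded in $\|\cdot\|_2$, modulo those with $\|\cdot\|_1\to0$. It is normed by $\lim\|\cdot\|_1$. The pairing
\[
(Q,B)=\lim\tfrac1n\tr(QB),\qquad Q\in\calH,\ B\in\calB,
\]
separates the points of $\calH$. Let $\calQ\subset\calH$ be the span of the Hessians $H(z)$, for all bounded $z$. We will show that $\dim\calQ=1$.

\begin{Lemma}\label{lem:finite}
The space $\calQ$ is finite-dimensional.
\end{Lemma}

\begin{proof}
Let $H_b=H(z_b)$, $1\leq b\leq d$, be linearly independent in $\calH$. Choose $B_1,\dots,B_d\in\calB$ with $(H_b,B_a)=\delta_{ab}$. Fix small $\theta,\tau>0$; constants will not depend on them. Let $g_1,\dots,g_m$ be independent copies of $g$, where $m=\lfloor\theta n\rfloor$. Put
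\[
v_{bj}=\tau^{-1/2}\big(\nabla F_{1-\tau}(z_b+\sqrt\tau g_j)-\nabla F(z_b)\big).
\]
Let $M$ be the $dm\times dm$ matrix with entries $\ip{B_ag_i}{H_bg_j}$. Such an entry has mean $\delta_{ij}(\delta_{ab}+o(1))$ and variance at most $C/n$. By Lemma \ref{lem:hermite} and Markov's inequality, we can fix the $g_j$ so that the matrix with columns $g_j$ has norm at most $3$, and
\[
\|M-I\|_{HS}^2\leq C\theta m,\qquad\sum_{b,j}|v_{bj}-H_bg_j|^2\leq C\tau m.
\]
The span $Z$ of all $z_b$ and $g_j$ has dimension at most $2\theta n$. By \eqref{eq:scaling}, both gradients in $v_{bj}$ lie in some $\calG_R(Z)$. By Proposition \ref{prop:linear} there is a subspace $W$ with $\dim W\leq(2C_0+o(1))m$ and $\dist(v_{bj},W)\leq2\sqrt\tau$ for all $b,j$.

The matrix $M'$ with entries $\ip{B_ag_i}{P_Wv_{bj}}$ has rank at most $\dim W$. Since the matrix with columns $B_ag_i$ is bounded, $\|M'-M\|_{HS}^2\leq C\tau m$. Therefore
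\[
dm-\dim W\leq\|M'-I\|_{HS}^2\leq C(\theta+\tau)m.
\]
Letting $\theta,\tau\to0$ gives $d\leq2C_0$.
\end{proof}

We next describe $\calQ$ in terms of the values of $f$. For bounded $z$ and positive semidefinite $\Sigma\in\calB$, put
\[
\Phi(z,\Sigma)=\lim\E f(z+\Sigma^{1/2}g).
\]
By \eqref{eq:D}, the symmetry of $g$ and concentration,
\begin{equation}\label{eq:Phi0}
\tfrac12(I,\Sigma)^{1/2}\leq\Phi(0,\Sigma)\leq D(I,\Sigma)^{1/2}.
\end{equation}
For a subspace $E$, let $\calB(E)=\{B\in\calB:B=P_EBP_E\}$. Let $\calB_+(E)$ consist of those $\Sigma\in\calB(E)$ with $\Sigma\geq cP_E$ for some constant $c>0$. Define $\calN_z(E)$ as the set of $B\in\calB(E)$ such that $\Phi(z,\Sigma+sB)=\Phi(z,\Sigma)$ whenever $s\in\R$ and $\Sigma,\Sigma+sB\in\calB_+(E)$. This is a linear space: a segment in the direction $B+B'$ can be followed inside $\calB_+(E)$ by short steps in the directions $B$ and $B'$.

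\begin{Lemma}\label{lem:null}
\textup{(i)} If $\Sigma'-\Sigma$ annihilates $\calQ$, then $\Phi(z,\Sigma)=\Phi(z,\Sigma')$ for all bounded $z$.

\textup{(ii)} If $B\in\calN_z(E)$ for all bounded $z\in\R^n$, then $B$ annihilates $\calQ$.
\end{Lemma}

\begin{proof}
(i) Put $B=\Sigma'-\Sigma$ and $\Sigma_s=\Sigma+sB$. For $t>0$,
\[
\frac d{ds}\E F_t(z+\Sigma_s^{1/2}g)=\frac1{2n}\E\tr\big(B\,\nabla^2F_t(z+\Sigma_s^{1/2}g)\big).
\]
By \eqref{eq:scaling} and Lemma \ref{lem:hermite}, $\frac1n\tr(B\nabla^2F_t)$ is bounded on $\R^n$ and tends to $0$ uniformly on each ball. So the derivative tends to $0$ uniformly in $s\in[0,1]$. Integrate, and let $t\to0$.

(ii) Suppose that $(H(z),B)\neq0$; changing the sign of $B$, we may assume it is positive. Write $P=P_E$. By convexity and integration by parts,
\[
\E f(z+g+sBg)-\E f(z+g)\geq s\,\E\ip{\nabla f(z+g)}{Bg}=\frac sn\tr(H(z)B).
\]
Since $(P+2sB)^{1/2}=P+sB+O(s^2)$ in operator norm, for a small fixed $s>0$ we get
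\[
\lim\E\Big[f\big(z+(I-P)g+(P+2sB)^{1/2}g\big)-f\big(z+(I-P)g+Pg\big)\Big]>0.
\]
Condition on $y=(I-P)g$, which is independent of $Pg$. The conditional expectation is bounded, and $|y|\leq2$ with probability $1-o(1)$. So there is a bounded $y$ with $\Phi(z+y,P+2sB)>\Phi(z+y,P)$. Thus $B\notin\calN_{z+y}(E)$.
\end{proof}

Write $Q|_E=P_EQP_E$.

\begin{Lemma}\label{lem:congruent}
Let $E_1,E_2$ be $k$-dimensional. There is a bijection $S:E_1\to E_2$, with $S$ and $S^{-1}$ bounded, such that $\calQ|_{E_1}\subset S^*\calQ S$ in $\calH$.
\end{Lemma}

\begin{proof}
Let $d=\dim\calQ$. The annihilator of $\calQ$ has codimension at most $d$ in $\calB(E_1)$. By Lemma \ref{lem:null} it is the intersection of the spaces $\calN_z(E_1)$. So it is the intersection of $d$ of them, corresponding to bounded points $z_1,\dots,z_d$.

Choose $E_0\subset E_1$ of codimension $d$, and an almost isometry
\[
T:E_0+\spn(z_1,\dots,z_d)\to E_2.
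\]
Let $S$ agree with $T$ on $E_0$, and map $E_1\cap E_0^\perp$ orthogonally onto $E_2\cap(TE_0)^\perp$. For $\Sigma\in\calB_+(E_1)$, the component of $\Sigma^{1/2}g$ orthogonal to $E_0$ has expected length $o(1)$. Hence
\[
\Phi(z_i,\Sigma)=\Phi(Tz_i,S\Sigma S^*).
\]
Suppose that $B\in\calB(E_1)$ annihilates $S^*\calQ S$, so that $SBS^*$ annihilates $\calQ$. By Lemma \ref{lem:null}(i), $B\in\calN_{z_i}(E_1)$ for all $i$. Thus $B$ annihilates $\calQ|_{E_1}$. The claim follows by finite-dimensional duality.
\end{proof}

For $Q\in\calH$, let $\mu_Q$ be the limit of the eigenvalue distributions, and put $\rk Q=1-\mu_Q(\{0\})$. By Lidskii's inequality, $Q\mapsto\mu_Q$ is well defined and $1$-Lipschitz for the Wasserstein distance $W_1$. So $\rk$ is lower semicontinuous, and it vanishes only at $Q=0$. For $S$ as in Lemma \ref{lem:congruent} we have $\rk(S^*QS)=\rk(Q|_{E_2})$, because singular values change by bounded factors.

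\begin{Lemma}\label{lem:generic}
There is a $k$-dimensional subspace $E$ such that $\rk(Q|_E)=\min(\rk Q,\kappa)$ for all $Q\in\calQ$.
\end{Lemma}

\begin{proof}
Let $E$ be uniformly random. We claim that for each $Q\in\calH$, the eigenvalue distribution of $Q|_E$ converges in probability to a measure $\mu'_Q$ with $1-\mu'_Q(\{0\})=\min(\rk Q,\kappa)$. For $Q\in\calB$ this is Theorem \ref{thm:free}. In general, replace by $0$ the eigenvalues of $Q$ of modulus greater than $R$. This changes $Q$, and hence $Q|_E$, by a matrix with $\|\cdot\|_1\leq C/R$ and of rank at most $Cn/R^2$. Letting $R\to\infty$, the first bound gives the convergence and the second gives the size of the atom.

By a diagonal argument, choose $E$ with $\mu_{Q|_E}=\mu'_Q$ for all $Q$ in a countable dense subset of $\calQ$. Both sides are $1$-Lipschitz in $Q$, so they agree on $\calQ$.
\end{proof}

\begin{Proposition}\label{prop:one}
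$\dim\calQ=1$.
\end{Proposition}

\begin{proof}
By Lemma \ref{lem:null}(i) and \eqref{eq:Phi0}, $\calQ\neq0$. By compactness of the unit sphere of $\calQ$, the rank attains a minimum $\rho>0$ on $\calQ\setminus\{0\}$.

Let $E_2$ be given by Lemma \ref{lem:generic}, and let $E_1$ be any $k$-dimensional subspace. Restriction to $E_2$ is injective on $\calQ$. By Lemma \ref{lem:congruent} with the two subspaces interchanged, $\dim\calQ|_{E_1}\geq\dim\calQ|_{E_2}$. So restriction to $E_1$ is injective too. Applying Lemma \ref{lem:congruent} as stated, we obtain
\begin{equation}\label{eq:rank}
\rk(Q|_{E_1})\geq\min(\rho,\kappa)\qquad\text{for all nonzero }Q\in\calQ\text{ and all }E_1.
\end{equation}

Take $Q$ of rank $\rho$, and let $E_1$ be spanned by $k$ eigenvectors with eigenvalues of smallest modulus. Then $\rk(Q|_{E_1})=(\rho-\alpha)_+$. This contradicts \eqref{eq:rank} unless $\rho=1$.

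Suppose that $\dim\calQ\geq2$, so that $\calQ\setminus\{0\}$ is connected. The conditions that $\mu_Q$ be supported in $[0,\infty)$, or in $(-\infty,0]$, define disjoint closed subsets of it, which are exchanged by $Q\mapsto-Q$. So some $Q$ satisfies neither condition. For some $0<\theta<\min(\alpha,\kappa)$, it has at least $l=\lfloor\theta n\rfloor$ positive and $l$ negative eigenvalues.

Pair the corresponding vectors of an orthonormal eigenbasis. In the plane of each pair choose $v\neq0$ with $\ip{Qv}v=0$. Let $E_1$ be spanned by these $l$ vectors and by $k-l$ of the remaining $n-2l$ eigenvectors. Each $v$ lies in the kernel of $Q|_{E_1}$. Thus $\rk(Q|_{E_1})\leq\kappa-\theta$, which contradicts \eqref{eq:rank}.
\end{proof}

We can now choose the right Euclidean structure.

\begin{Corollary}\label{cor:scalar}
After a linear change of coordinates, which only changes $D$ in \eqref{eq:D}, the following hold.
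\begin{enumerate}
\item[(i)] For bounded $z$, $\|H(z)-\frac{\tr H(z)}nI\|_1\to0$.
\item[(ii)] If $T:E_1\to E_2$ is an almost isometry of $k$-dimensional subspaces, then $\|T^*T-P_{E_1}\|_2\to0$. Moreover, $F_t(Tz)-F_t(z)\to0$ for all $t>0$ and all bounded $z\in E_1$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Let $Q$ be a positive semidefinite generator of $\calQ$ with $(Q,I)=1$. By Lemma \ref{lem:null}(i) and homogeneity, $\Phi(0,\Sigma)=(Q,\Sigma)^{1/2}\Phi(0,I)$. So \eqref{eq:Phi0} gives
\[
(4D^2)^{-1}(I,\Sigma)\leq(Q,\Sigma)\leq4D^2(I,\Sigma).
\]
Apply this to spectral projections of $Q$. It shows that only $o(n)$ eigenvalues lie outside $[(5D^2)^{-1},5D^2]$. Replacing them by $1$ does not change the class of $Q$ in $\calH$. Now replace $f$ by a suitable constant multiple of $f\circ Q^{-1/2}$. We get a homogeneous sequence for which $\Phi(z,\Sigma)$ depends on $\Sigma$ only through $(I,\Sigma)$.

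For this sequence, Lemma \ref{lem:null}(ii) with $E=\R^n$ shows that every $B$ with $(I,B)=0$ annihilates the Hessians. This proves (i).

For positive semidefinite $\Sigma\in\calB(E_1)$ and bounded $z\in E_1$, we have $\Phi(Tz,T\Sigma T^*)=\Phi(z,\Sigma)$. Taking $z=0$ gives $(T^*T,\Sigma)=(I,\Sigma)$. So the bounded sequence $T^*T-P_{E_1}$ tends to $0$ in $\|\cdot\|_1$, and hence in $\|\cdot\|_2$. Taking $\Sigma=(t/\kappa)P_{E_1}$ now gives $\Phi(Tz,tI)=\Phi(z,tI)$.
\end{proof}

\section{Extremal pairs}\label{sec:extremal}

We work in the coordinates of Corollary \ref{cor:scalar}. The point of the next statement is that the bound on the size of $\calA$ does not involve $\zeta$.

\begin{Proposition}\label{prop:few}
Let $t,\zeta\in(0,1)$. There are a smooth $D$-Lipschitz function $G$ with $|G-F_t|\leq\zeta^2$, and a set $\calA\subset\R^n$ of at most $(6/\sqrt t)^n$ points, with the following property. For every $|z|\leq1$ there are $c\in[0,D/\sqrt t]$ and $h\in\calA$ such that $|\nabla G(z)-cz-h|\leq\zeta$.
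\end{Proposition}

\begin{proof}
\textit{Step 1: bound the Hessian.}
Consider the Moreau envelope
\[
\varphi(y)=\min_x\big(F_\lambda(x)+|x-y|^2/2\lambda\big),
\]
where $\lambda>0$ is so small that $|\varphi-f|\leq D\sqrt\lambda+\lambda D^2/2\leq\zeta^2$. It is smooth, convex and $D$-Lipschitz. The minimizer $x$ satisfies $|x-y|\leq\lambda D$, and $\nabla^2\varphi(y)=A(I+\lambda A)^{-1}$ with $A=\nabla^2F_\lambda(x)$. So $0\leq\nabla^2\varphi\leq I/\lambda$. Put $c(y)=\Delta\varphi(y)/n$. By Corollary \ref{cor:scalar}(i) and the bound on the operator norm,
\begin{equation}\label{eq:almostscalar}
\|\nabla^2\varphi(y)-c(y)I\|_2\to0\qquad\text{for bounded }y.
\end{equation}
Define $G(z)=\E\varphi(z+\sqrt t\,g)$. Then $|G-F_t|\leq\zeta^2$.

\textit{Step 2: concentration of the gradient.}
Fix $|z|\leq1$. Write $y=z+\sqrt t\,g$, $\xi=\nabla\varphi(y)$ and $\bar c(z)=\E c(y)$. For a standard Gaussian vector $\gamma$ and a Lipschitz vector field $v$, integration by parts gives
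\[
\E\big(\ip\gamma{v(\gamma)}-\operatorname{div}v(\gamma)\big)^2\leq\E|v|^2+\E\|\nabla v\|_{HS}^2.
\]
Applied to $\xi$ as a function of $\gamma=\sqrt n\,g$, this yields
\[
\E\big(\ip g\xi-\sqrt t\,c(y)\big)^2\leq(D^2+\lambda^{-2})/n.
\]
Also $\sqrt t\,\bar c(z)=\E\ip g\xi\leq D$. By the Poincar\'e inequality, $\ip g\xi$ has variance $O(1/n)$. Hence $c(y)$ has variance $o(1)$. The Poincar\'e inequality and \eqref{eq:almostscalar} now give
\[
\E\big|\xi-\nabla G(z)-\bar c(z)\sqrt t\,g\big|^2\leq t\,\E\|\nabla^2\varphi(y)-\bar c(z)I\|_2^2=o(1).
\]
Put $h(z)=\nabla G(z)-\bar c(z)z$. We have shown that, uniformly in $|z|\leq1$, with probability $1-o(1)$,
\begin{equation}\label{eq:decode}
|y|\leq3\qquad\text{and}\qquad|\nabla\varphi(y)-\bar c(z)y-h(z)|<\zeta/10.
\end{equation}

\textit{Step 3: packing.}
Divide $[0,D/\sqrt t]$ into a bounded number of intervals of length at most $\zeta/10$. Fix one of them, and a point $c_0$ in it. Let $h(z_1),\dots,h(z_N)$ be a maximal $\zeta$-separated family among the $h(z)$ for which $\bar c(z)$ lies in this interval. The sets
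\[
\Omega_i=\{y:|y|\leq3,\ |\nabla\varphi(y)-c_0y-h(z_i)|<\zeta/2\}
\]
are disjoint. By \eqref{eq:decode}, $z_i+\sqrt t\,g\in\Omega_i$ with probability at least $\frac12$. So $\vol\Omega_i\geq\frac12(2\pi t/n)^{n/2}$. The ball of radius $3$ has volume at most $(18\pi e/n)^{n/2}$, and therefore $N\leq2(9e/t)^{n/2}$. Let $\calA$ be the union of these families over all the intervals. Since $9e<36$, it has at most $(6/\sqrt t)^n$ points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:seq}]
Fix $t,\sigma\in(0,1)$. Let $\chi(a)=\sigma a-2D\min(a,0)^2$, so that $\sigma\leq\chi'\leq1+4D$ on $[-1,1]$. For unit vectors $z,z'$ put
\[
\Psi(z,z')=F_t(z)-F_t(z')+\chi(\ip z{z'}).
\]
Note that $\Psi(z,z)=\sigma$ and $\Psi(z,-z)\leq-\sigma$. For a subspace $W$, let $M(W)$ be the limit of the maximum of $\Psi$ over unit vectors of $W$.

Let $M_*$ be the infimum of $M(W)$ over subspaces of codimension $o(n)$. It is attained. Indeed, take a minimizing family $W_1,W_2,\dots$, and intersect its first $j(\nu)$ members, where $j(\nu)\to\infty$ slowly enough that the codimension is still $o(n)$. Fix a minimizer $X$.

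\textit{Step 1: $M(E)=M_*$ for every $k$-dimensional $E\subset X$.}
Let $\epsilon>0$. Choose a maximal family of pairs of unit vectors $z_j,z_j'\in X$, $1\leq j\leq J$, with $\Psi(z_j,z_j')\geq M_*-\epsilon$ and with mutually orthogonal spans. Their orthogonal complement in $X$ contains no further such pair. So it cannot have codimension $o(n)$, and $\lim J/n>0$.

Discarding some pairs, we may assume that $J\leq k/2$. Let $E_1$ be a $k$-dimensional subspace containing them, let $T:E_1\to E$ be an almost isometry, and put $A=T^*T-P_{E_1}$. By Corollary \ref{cor:scalar}(ii),
\[
\sum_j\big(|Az_j|^2+|Az_j'|^2\big)\leq2n\|A\|_2^2=o(n).
\]
So for some $j$, the map $T$ preserves the lengths and the inner product of $z_j,z_j'$ up to $o(1)$. It also preserves $F_t$ up to $o(1)$. Normalizing $Tz_j$ and $Tz_j'$, we get $M(E)\geq M_*-\epsilon$. The reverse inequality $M(E)\leq M_*$ holds because $E\subset X$.

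\textit{Step 2: choose $E$ far from $\calA$.}
Fix $\epsilon\in(0,1)$. Let $\zeta$ be small in terms of $\epsilon,t,D,\alpha$, and take $G$ and $\calA$ from Proposition \ref{prop:few}. Let $E$ be a uniformly random $k$-dimensional subspace of $X$. For a unit vector $v\in X$, the variable $\dist(v,E)^2$ has a beta distribution, and
\[
\mathbb P(\dist(v,E)\leq\rho)\leq2^n\rho^{\dim X-k}.
\]
We have $\dim X-k\geq\alpha n/2$, and $(12/\sqrt t)^n(\sqrt\zeta/\epsilon)^{\alpha n/2}<1$ for small $\zeta$. So we can fix $E$ such that
\begin{equation}\label{eq:avoid}
h\in\calA\ \text{ and }\ \dist(P_Xh,E)\leq\sqrt\zeta\quad\Longrightarrow\quad|P_Xh|<\epsilon.
\end{equation}

\textit{Step 3: $M_*\leq\sigma$.}
Here constants depend only on $t$ and $D$. By Step 1, there are unit vectors $z,z'\in E$ with $\Psi(z,z')\geq M_*-\zeta^2$. Also $\Psi\leq M_*+\zeta^2$ on unit vectors of $X$. Define $\Psi_G$ like $\Psi$, with $G$ in place of $F_t$, so that $|\Psi_G-\Psi|\leq2\zeta^2$. Let $(y,y')$ maximize
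\[
\Psi_G(y,y')-|y-z|^2-|y'-z'|^2
\]
over unit vectors of $X$. Comparing with $(z,z')$, we get
\[
|y-z|^2+|y'-z'|^2\leq6\zeta^2,\qquad\Psi(y,y')\geq M_*-5\zeta^2.
\]
Put $\beta=\chi'(\ip y{y'})$. The Lagrange condition in the variable $y$ is
\[
P_X\nabla G(y)+\beta y'-2(y-z)=\mu y,
\]
and it shows that $|\mu|\leq C$. By Proposition \ref{prop:few}, there are $h\in\calA$ and $c\in[0,D/\sqrt t]$ with
\begin{equation}\label{eq:critical}
|P_Xh-(\mu-c)y+\beta y'|\leq6\zeta.
\end{equation}
As $y$ and $y'$ are within $3\zeta$ of $E$, we get $\dist(P_Xh,E)\leq C\zeta\leq\sqrt\zeta$. So $|P_Xh|<\epsilon$ by \eqref{eq:avoid}. Since $\beta\geq\sigma$, \eqref{eq:critical} then gives $\dist(y',\R y)\leq(\epsilon+6\zeta)/\sigma$. Thus $y'$ is within $C(\epsilon+\zeta)/\sigma$ of $y$ or of $-y$. In both cases,
\[
M_*\leq\sigma+C(\epsilon+\zeta)/\sigma+5\zeta^2.
\]
Let $\zeta\to0$ and then $\epsilon\to0$.

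\textit{Step 4: conclusion.}
By Step 3, $F_t(z)-F_t(z')\leq\sigma+o(1)$ for orthogonal unit vectors $z,z'\in X$. Any two unit vectors of $X$ are orthogonal to a third. So the oscillation of $f$ on the unit sphere of $X$ is at most $2\sigma+2D\sqrt t+o(1)$. By \eqref{eq:D}, its maximum there is at least $1$. For small $\sigma$ and $t$, a $k$-dimensional subspace $E\subset X$ therefore satisfies
\[
\lim d_{BM}(E,\ell_2^k)\leq(1-2\sigma-2D\sqrt t)^{-1}.
\]
The left side is the same for all $k$-dimensional subspaces of $\R^n$, because $\delta\to0$. Letting $\sigma,t\to0$ completes the proof.
\end{proof}

\section{The stable Banach conjecture in all dimensions}\label{sec:banach}

For a norm $f$, put $f^s(x)=\max(f(x),f(-x))$. An almost isometry for $f$ is also one for $f^s$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose the theorem fails for some $\alpha,\epsilon$. Then there are counterexamples $(V_\nu,f_\nu)$ and $k_\nu$, with $\delta_\nu\to0$. Every $k_\nu$-dimensional subspace of $V_\nu$ is at distance at least $(1+\epsilon)/(1+\delta_\nu)$ from Euclidean space. Passing to a subsequence, we may assume that $k_\nu$ tends to infinity or is constant.

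Assume that $k_\nu\to\infty$, and put $\kappa=1-\alpha$. Replace $V_\nu$ by a subspace of dimension $n_\nu=\lceil k_\nu/\kappa\rceil$. Then $k_\nu=\lfloor\kappa n_\nu\rfloor$. Theorem \ref{thm:MT}, applied to $f_\nu^s$, gives coordinates in which \eqref{eq:D} holds. We obtain a homogeneous sequence that contradicts Theorem \ref{thm:seq}.

Assume that $k_\nu=k$. Pass to a further subsequence, and replace $V_\nu$ by a subspace of dimension $m=k+2$ if possible, and $m=k+1$ otherwise. By John's theorem we may assume that $|x|\leq f_\nu^s(x)\leq\sqrt m\,|x|$ on $\R^m$. By the Arzel\`a--Ascoli theorem, we may assume that $f_\nu$ converges locally uniformly to a function $f$. The almost isometries and their inverses are bounded. So any two $k$-dimensional subspaces are related by a linear bijection that preserves $f$.

By Theorem \ref{thm:banach}, the symmetric norms $f^s$ and $p(x)=f(x)+f(-x)$ are both Euclidean. The quadratic form $4(f^s)^2-p^2$ is nonnegative, and it vanishes exactly where $f(x)=f(-x)$. By the intermediate value theorem, every plane contains a nonzero vector with this property. So the kernel of the form has codimension at most one, and it contains a $k$-dimensional subspace $E$. On $E$ the limit $f=f^s$ is Euclidean. Thus $d_{BM}((E,f_\nu),\ell_2^k)\to1$, a contradiction.
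\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:whole}]
Take a sequence of counterexamples with $\delta_\nu\to0$, and again suppress $\nu$. By Theorem \ref{thm:main}, all subspaces of dimension at most $k$ are $(1+o(1))$-Euclidean, uniformly. In particular $f^s\leq(1+o(1))f$.

If $n$ is constant along a subsequence, pass to a limit norm as above. All its planes are Euclidean. So it satisfies the parallelogram identity and is Euclidean, a contradiction.

Now let $n\to\infty$. Apply Theorem \ref{thm:MT} to $f^s$, with the proportion $\alpha$. We may assume that \eqref{eq:D} holds. Every subspace $Z$ with $\dim Z\leq k$ then carries a quadratic form $q_Z$ with $|f(x)^2-q_Z(x)|\leq o(1)|x|^2$ on $Z$.

Let $b=\lceil4/\alpha\rceil$. For large $n$ we have $b\leq k$, and $\R^n$ is an orthogonal sum $X_1\oplus\dots\oplus X_b$ with $\dim X_i\leq k/2$. For $x=\sum x_i$ with $x_i\in X_i$, define the quadratic form
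\[
q(x)=\sum_{i<j}q_{X_i+X_j}(x_i+x_j)-(b-2)\sum_iq_{X_i}(x_i).
\]
Fix $x$, and let $Z=\spn(x_1,\dots,x_b)$. Like every quadratic form, $q_Z$ satisfies
\[
q_Z(x)=\sum_{i<j}q_Z(x_i+x_j)-(b-2)\sum_iq_Z(x_i).
\]
Compare each term in the two displays with the corresponding value of $f^2$. As $b$ is fixed, we get $|f(x)^2-q(x)|\leq o(1)|x|^2$, uniformly in $x$. Since $f(x)\geq|x|/2$, it follows that $d_{BM}(V,\ell_2^n)\to1$, a contradiction.
\end{proof}

\end{document}
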